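\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\title[Integral points and small values of binary forms]{Almost all elliptic curves and almost all Thue equations have no integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D59, 11G05, 11D25, 11J68, 11R16}
\keywords{Thue equation, integral points, elliptic curve, monogenic field, interpolation determinant}

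\begin{document}

\begin{abstract}
We prove that almost all elliptic curves over $\Q$, ordered by height, have no integral point, that the integers of the form $y^2-x^3$ have density zero, and that almost all cubic fields are not monogenic. The results are unconditional and come with power savings. They are deduced from the fact that almost every integral binary form of degree $d\ge3$ and height at most $H$ takes no non-zero value of absolute value below $H^{1-\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

Two of the oldest finiteness theorems for Diophantine equations concern integral points on curves. Thue showed that $F(x,y)=m$ has finitely many integer solutions when $F$ is an irreducible binary form of degree at least three. Mordell and Siegel showed the same for the elliptic curve
\[
E_{A,B}:\ y^2=x^3+Ax+B,\qquad A,B\in\Z,\quad 4A^3+27B^2\neq0.
\]
A typical equation of either kind is expected to have no integer solution at all. The difficulty is that the known bounds for the solutions, which go back to Baker \cite{Baker}, are exponential in the coefficients. This is far beyond the range in which solutions can be counted directly.

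For elliptic curves, a positive proportion have no integral point, by the work of Bhargava and Shankar \cite{BS3} on curves of rank zero. Alp\"oge \cite{Alpoge} proved that the average number of integral points is bounded, and Alp\"oge and Ho \cite{AH} bounded the second moment. The average is conjectured to be zero. Density zero statements, with logarithmic savings, have been obtained in families of quadratic twists by Chan \cite{Chan} and by Browning and Chan \cite{BC}.

For Thue equations, Akhtari and Bhargava \cite{AB} proved that in every degree $d\ge3$ a positive proportion are insoluble although they are soluble everywhere locally. Dietmann and Marmon \cite{DM} obtained a density one statement for diagonal equations, assuming the $abc$ conjecture. The cubic case governs the monogenicity of cubic fields. Here Alp\"oge, Bhargava and Shnidman \cite{ABS} showed that a positive proportion of cubic fields are not monogenic despite having no local obstruction, and the expected proportion of monogenic fields is again zero.

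In this paper we prove these expectations. Let $\mc E(X)$ be the set of curves $E_{A,B}$ with $\max\{4|A|^3,27B^2\}\le X$ for which no prime $p$ satisfies both $p^4\mid A$ and $p^6\mid B$. Then $\#\mc E(X)\asymp X^{5/6}$. We write $E(\Z)$ for the set of integer solutions of the equation of $E$.

\begin{thm}\label{thm:ell}
There is a constant $\delta>0$ such that
\[
\sum_{E\in\mc E(X)}\#E(\Z)\ll X^{5/6-\delta}.
\]
In particular, almost all elliptic curves have no integral point, and the average number of integral points is zero.
\end{thm}

\begin{thm}\label{thm:mordell}
There is a constant $\delta>0$ such that $y^2=x^3+k$ has an integer solution for only $O(X^{1-\delta})$ integers $k$ with $|k|\le X$.
\end{thm}

For a number field $K$, let $m(K)$ be the least index $[\mc O_K:\Z[\xi]]$, where $\xi\in\mc O_K$ generates $K$. The field is \emph{monogenic} if $m(K)=1$. There are $\asymp X$ cubic fields with $|\Delta_K|\le X$ \cite{DH}, and they all satisfy $m(K)\ll|\Delta_K|^{1/4}$.

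\begin{thm}\label{thm:cubic}
For every $\eps>0$ there is a $\delta>0$ such that all but $O_\eps(X^{1-\delta})$ cubic fields with $|\Delta_K|\le X$ satisfy
\[
m(K)>|\Delta_K|^{1/4-\eps}.
\]
In particular, almost all cubic fields are not monogenic.
\end{thm}

All three theorems are consequences of our main result, which concerns binary forms. The \emph{height} of a form $F$ is the largest absolute value of its coefficients, and we put
\[
m(F):=\min\{|F(x,y)| : (x,y)\in\Z^2\setminus\{0\}\}.
\]

\begin{thm}\label{thm:main}
Let $d\ge3$ and $0<\eps<1$. There is a $\delta=\delta(d,\eps)>0$ such that the number of irreducible integral binary forms $F$ of degree $d$ and height at most $H$ with
\[
m(F)\le H^{1-\eps}
\]
is $O_{d,\eps}(H^{d+1-\delta})$.
\end{thm}

The exponent $1$ is best possible, since $m(F)\le|F(1,0)|\le H$. Together with \cite{AB}, the theorem shows that for fixed $m\ne0$ almost all of the everywhere locally soluble equations $F(x,y)=m$ fail the integral Hasse principle. The constants $\delta$ are effective but very small, and we do not approach the expected sizes of the exceptional sets.

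We outline the proof. The forms are grouped into short arithmetic progressions $F+hqG$, $0\le h\le L$, where $L$ is a small power of $H$. Along such a progression the roots are slowly varying holomorphic functions of $h$. By Baker's theorem, the sizes of the solutions fall into $O(\log H)$ ranges. It therefore suffices to show that boundedly many members of a progression have a solution in a given range.

The roots give rise to a linear differential system of rank $d-1$ in the variable $h$. Each large solution of a Thue inequality provides an integral initial value for this system, and the resulting solutions of the system are almost proportional to one another. Hence an interpolation determinant built from their Taylor coefficients is very small, while a Wronskian argument shows that it can be chosen non-zero. With a single Thue equation, the denominators of the Taylor coefficients would be too large for a contradiction. With $R$ equations we need only a fraction $1/R$ of the derivatives at each point, and this makes the denominators harmless. Solutions of polynomial size are treated by a determinant without derivatives.

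The ingredients have a long history. The use of a differential system near a point, with a Wronskian zero estimate, comes from the work of Siegel and Shidlovskii \cite{Shid}; see also Bombieri \cite{Bombieri} and Chudnovsky \cite{Chud} for $G$-functions and algebraic functions. Interpolation determinants were developed by Bombieri and Pila \cite{BP} and by Laurent \cite{Laurent}, and Huxley \cite{Huxley} used rational interpolation to count rational points close to a curve. The closest result we know for solutions of arbitrary polynomial size is the recent theorem of Diao \cite{Diao}: the fundamental solution of $t^2-Du^2=1$ exceeds any fixed power of $D$ for almost all $D$, with a power saving.

Section~\ref{sect:pre} collects the results we quote on Thue equations, the differential system, and some reduction theory. Section~\ref{sect:den} contains the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:ell}--\ref{thm:cubic} are deduced in Section~\ref{sect:app}.

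\subsection*{Notations}
We write $\|\cdot\|$ for the largest absolute value of the entries of a vector or matrix. A function is holomorphic on a closed disc if it is so on a neighbourhood of it. Matrices act on forms by $(F\circ\gamma)(v)=F(\gamma v)$, and a \emph{class} of integral forms is an $\SL_2(\Z)$-orbit. The statements $f\ll g$ and $f=O(g)$ both mean $|f|\le cg$ for a constant $c$, and $f\asymp g$ means $f\ll g\ll f$. Implied constants may depend on $d$ and $\eps$.

\section{Preliminaries}\label{sect:pre}

\subsection{Thue equations}
We use two classical theorems. The first is a weak form of Baker's bound; sharper versions are in \cite{BG}.

\begin{thm}[Baker \cite{Baker}]\label{thm:baker}
For each $d\ge3$ there is a constant $c_0$ with the following property. If $F$ is an irreducible integral binary form of degree $d$ and height at most $H$, and $x,y\in\Z$ satisfy $0<|F(x,y)|\le H$, then $\log\max\{|x|,|y|\}\le(2H)^{c_0}$.
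\end{thm}

\begin{thm}[Bombieri--Schmidt \cite{BSch}]\label{thm:bs}
If $F$ is an irreducible integral binary form of degree $d\ge3$, then $F(x,y)=1$ has $O(d)$ integer solutions, with an absolute implied constant.
\end{thm}

\subsection{A differential system for the roots}
Let $f(x)=a_0x^d+\dots+a_d$ be a polynomial with $a_0\Disc(f)\ne0$. To a root $\theta$ we attach the column vector
\begin{equation}\label{eq:Theta}
\Theta=\frac1{f'(\theta)}\,(1,\theta,\dots,\theta^{d-2})^{\mathsf T}.
\end{equation}
By Euler's identities, the sum of $\theta^l/f'(\theta)$ over all roots is $0$ for $0\le l\le d-2$, and is $1/a_0$ for $l=d-1$. In particular the $d$ vectors \eqref{eq:Theta} sum to zero.

\begin{lem}\label{lem:ode}
There are an integer $\nu\ge1$ and $(d-1)\times(d-1)$ matrices $M_0,\dots,M_d$ over $\Z[a_0,\dots,a_d]$, depending only on $d$, such that for every root $\theta$
\[
(a_0\Disc(f))^\nu\,\frac{\partial\Theta}{\partial a_i}=M_i\Theta\qquad(0\le i\le d).
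\]
\end{lem}

\begin{proof}
Treat the $a_i$ as indeterminates, and put $\mc R=\Z[a_0,\dots,a_d,(a_0\Disc(f))^{-1}]$. The element $f'(\theta)$ is a unit of $\mc R[\theta]$, so the elements $\theta^l/f'(\theta)$ with $0\le l\le d-1$ form an $\mc R$-basis of this ring. The ring is stable under $\partial/\partial a_i$, because $\partial\theta/\partial a_i=-\theta^{d-i}/f'(\theta)$. The derivation commutes with the trace, so it preserves the submodule of elements of trace zero. By Euler's identities the entries of $\Theta$ form a basis of that submodule. It remains to clear denominators.
\end{proof}

\subsection{Reduction of binary forms}
Let $\mc C_d(H)$ be the set of classes of irreducible integral binary forms of degree $d$ which are $\SL_2(\R)$-equivalent to a real form of height at most $H$. The next two lemmas are standard in orbit counting (compare \cite[Section 2]{BS2}). We include the proofs.

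\begin{lem}\label{lem:cusp}
Let $d\ge3$ and $H,\tau\ge1$. All but $O(H^{d+1}\tau^{-2})$ classes in $\mc C_d(H)$ contain a form of height $O(\tau^dH)$.
\end{lem}

\begin{proof}
Put $a(t)=\left(\begin{smallmatrix}1/t&0\\0&t\end{smallmatrix}\right)$ and $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$. By Gauss reduction, each class contains a form $F=F_1\circ(\sigma a(t)n(u))$, where $F_1$ has height at most $H$, $\sigma$ is a rotation, $t\ge1/2$ and $|u|\le1/2$. For an integer $b$ with $|b|\le t^2$ we have
\[
a(t)n(u+b)=n\big((u+b)/t^2\big)a(t).
\]
Hence the coefficient of $x^{d-i}y^i$ in $F\circ n(b)$ is $O(Ht^{2i-d})$. Taking $b=0$, we see that $F$ has height $O(\tau^dH)$ if $t\le\tau$.

Now consider the classes with $s<t\le2s$, where $s\ge1$. If there is one, then $Hs^{-d}\gg1$, because the coefficient of $x^d$ is a non-zero integer. The number of integral forms satisfying the above bounds is then
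\[
\ll\prod_{i=0}^dHs^{2i-d}=H^{d+1}.
\]
Each of our classes accounts for $\gg s^2$ of them, since the forms $F\circ n(b)$ have distinct coefficients of $x^{d-1}y$. So there are $O(H^{d+1}s^{-2})$ such classes. We sum over $s=\tau,2\tau,4\tau,\dots$.
\end{proof}

The invariants of a quartic form $ax^4+bx^3y+cx^2y^2+exy^3+gy^4$ are
\[
I=12ag-3be+c^2,\qquad J=72acg+9bce-27ae^2-27gb^2-2c^3.
\]

\begin{lem}\label{lem:real}
Let $F$ be a real binary form with $\Disc(F)\neq0$.
\begin{enumerate}[label=(\arabic*)]
\item If $F$ is cubic, it is $\SL_2(\R)$-equivalent to a form of height $O(|\Disc(F)|^{1/4})$.
\item If $F$ is quartic, it is $\SL_2(\R)$-equivalent to a form of height $O(|I|^{1/2}+|J|^{1/3})$.
\end{enumerate}
\end{lem}

\begin{proof}
The non-degenerate real cubic forms make up two $\GL_2(\R)$-orbits, and the discriminant is homogeneous of degree four. This gives (1).

A quartic is a product of two real quadratic forms, which we may choose so that either one of them is definite or their pairs of roots do not interlace. They can then be diagonalised simultaneously. After a diagonal substitution we get $ax^4+cx^2y^2+gy^4$ with $|a|=|g|$. Now $8c^3-6Ic+J=0$ and $12ag=I-c^2$, which gives (2).
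\end{proof}

\section{Density results}\label{sect:den}

In this section we prove Theorem~\ref{thm:main}. Throughout, $d$ and $\eps$ are fixed and $H$ is sufficiently large in terms of them.

\subsection{The setup}\label{sect:setup}
Put
\[
\eta=\frac{\eps}{4d^3},\qquad q=\lceil H^{1-\eps/2}\rceil,\qquad Z=H^{\eps/4},\qquad L=\lfloor H^\kappa\rfloor,\qquad c_1=\frac{180d}{\eps}.
\]
The constant $\kappa=\kappa(d,\eps)>0$ will be fixed at the end of Section~\ref{sect:small}, after all the other constants. For now we only require
\begin{equation}\label{eq:kappa}
\kappa\le\frac1{24dc_1}.
\end{equation}

Let $G(x,y)=x^d-xy^{d-1}-y^d$. The polynomial $G(x,1)$ is irreducible with Galois group $S_d$ over $\Q$ \cite{Osada}. We call an integral form $F$ of degree $d$ and height at most $H$ \emph{generic} if
\begin{enumerate}[label=(\roman*)]
\item $|F(1,0)|\ge H^{1-\eta}$,
\item $|\Disc(F)|\ge H^{2d-2-\eta}$, and
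\item the polynomial $\Disc(F+tG)\in\Z[t]$ has no repeated root.
\end{enumerate}
The polynomial in (iii) has degree $2d-2$ and leading coefficient $\Disc(G)$.

\begin{lem}\label{lem:generic}
All but $O(H^{d+1-\eta/(2d)})$ integral forms of degree $d$ and height at most $H$ are generic.
\end{lem}

\begin{proof}
Condition (i) fails for $O(H^{d+1-\eta})$ forms. The forms of height at most $H$ lie in $O(H^d)$ sets $F+\Z G$. In each of them, (ii) can fail for $F+tG$ only if $t$ is within $H^{1-\eta/(2d-2)}$ of a root of $\Disc(F+tG)$. Finally, the discriminant is an irreducible polynomial in the coefficients, and it does not vanish at $G$. So the discriminant with respect to $t$ of $\Disc(F+tG)$ is a non-zero polynomial in the coefficients of $F$, and (iii) fails for $O(H^d)$ forms.
\end{proof}

Until the end of Section~\ref{sect:small} we fix a generic form $F$, and we write
\[
F_z=F+zqG,\qquad f_z(x)=F_z(x,1).
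\]
All estimates are uniform in $F$. For complex $z$ with $|z|\le Z$ we have $|zq|\le2H^{1-\eps/4}$. By (i) and (ii), on this disc
\[
H^{1-\eta}\ll|F_z(1,0)|\ll H,\qquad |\Disc(F_z)|\gg H^{2d-2-\eta}.
\]
Hence the roots $\theta_1(z),\dots,\theta_d(z)$ of $f_z$ are holomorphic for $|z|\le Z$. They satisfy
\begin{equation}\label{eq:roots}
|\theta_j|\ll H^\eta,\qquad|\theta_i-\theta_j|\gg H^{-d^2\eta}\quad(i\ne j).
\end{equation}
The first bound is Cauchy's bound for the roots of a polynomial. The second follows from the first and from $\prod_{i<j}|\theta_i-\theta_j|\gg H^{-\eta/2}$.

\begin{lem}\label{lem:galois}
The Galois group of $f_z$ over $\CC(z)$ is $S_d$.
\end{lem}

\begin{proof}
Put $s=1/(qz)$. The polynomial $sF(x,1)+G(x,1)$ specialises at $s=0$ to $G(x,1)$, so the Galois group over $\Q(z)$ is $S_d$. The group over $\CC(z)$ is a normal subgroup of it, and by (iii) it is not contained in $A_d$.
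\end{proof}

Call an integer $h$ with $0\le h\le L$ \emph{exceptional} if $F_h$ is irreducible, has height at most $H$, and satisfies $m(F_h)\le H^{1-\eps}$. For each exceptional $h$, fix coprime integers $x_h$ and $y_h\ge0$ with
\begin{equation}\label{eq:sol}
0<|F_h(x_h,y_h)|\le H^{1-\eps}.
\end{equation}
Since $|F_h(1,0)|\gg H^{1-\eta}$, we have $y_h\ge1$. Choose $j$ such that $\theta_j(h)$ is a root nearest to $x_h/y_h$. By \eqref{eq:roots}, every other root is at distance $\gg H^{-d^2\eta}$ from $x_h/y_h$. Factoring $F_h$ in \eqref{eq:sol}, we get $|x_h-\theta_j(h)y_h|\ll H^{-\eps+d^3\eta}y_h^{1-d}$, and so
\begin{equation}\label{eq:approx}
|x_h-\theta_j(h)y_h|\le Z^{-2}y_h^{1-d}.
\end{equation}

There is a unique number $Q$ of the form $Z^{(11/10)^n}$, with $n\ge0$ an integer, such that
\begin{equation}\label{eq:level}
Q\le Zy_h<Q^{11/10}.
\end{equation}
We call $(j,Q)$ the \emph{type} of $h$. By Theorem~\ref{thm:baker}, every type that occurs satisfies
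\begin{equation}\label{eq:baker}
\log Q\le H^{c_0+1}.
\end{equation}
Therefore only $O(\log H)$ types occur. We shall show that each of them occurs $O(1)$ times.

\subsection{An interpolation determinant}
For $Q\ge Z$ we define
\begin{equation}\label{eq:N}
k=\left\lceil\frac{16d\log Q}{\eps\log H}\right\rceil,\qquad N=10k.
\end{equation}
Since $\log Q\ge(\eps/4)\log H$, we have $k\le18d\log Q/(\eps\log H)$. Thus
\begin{equation}\label{eq:HN}
H^N\le Q^{c_1}.
\end{equation}

\begin{prp}\label{prp:det}
Let $2\le r\le d$, let $Q\ge Z$, and let $\alpha$ be a positive integer. Let $\mc H$ be a set of integers in $[0,L]$. Suppose that $\Psi$ and $\psi_h$ $(h\in\mc H)$ are holomorphic functions on the disc $|z|\le Z$, with values in the column vectors $\CC^r$, and that there are $\gamma_h\in\CC$ such that on this disc
\begin{equation}\label{eq:hyp}
\|\Psi\|\le1,\qquad|\gamma_h|\le Q^{6(r-1)/5},\qquad\|\psi_h-\gamma_h\Psi\|\le Q^{-19/10}.
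\end{equation}
Let $\mc M$ be the matrix with entries
\[
\frac1{i!}\,(P\psi_h)^{(i)}(h).
\]
Its rows are indexed by the pairs $(h,i)$ with $h\in\mc H$ and $0\le i<\alpha$. Its columns are indexed by the $rN$ row vectors $P=z^le$, where $0\le l<N$ and $e$ is a standard basis vector. Then every $rN\times rN$ minor of $\mc M$ has absolute value at most $Q^{-N/4}$.
\end{prp}

\begin{proof}
Put $V=Q^{6(r-1)/5}$ and $\omega=Q^{-19/10}$, so that $1\le V/\omega\le Q^{2d}$. Let $T$ be the Taylor polynomial of $\Psi$ at $0$ consisting of the terms of degree less than $k$. By \eqref{eq:kappa} we have $2L/Z\le H^{-\eps/8}\le1/2$. For $|z|\le2L$, Cauchy's estimates give
\[
\|T\|\le2,\qquad\|\Psi-T\|\le2H^{-\eps k/8}\le2Q^{-2d},
\]
and therefore $\|\psi_h-\gamma_hT\|\le3\omega$.

Write $\mc M=\mc M_1+\mc M_2$, where $\mc M_1$ is formed with $\gamma_hT$ in place of $\psi_h$. The column of $\mc M_1$ indexed by $P$ is a linear function of the scalar polynomial $PT$, whose degree is less than $N+k$. Hence
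\[
\operatorname{rank}\mc M_1\le N+k=\tfrac{11}{10}N.
\]
By Cauchy's estimates on the circles $|z-h|=1$, the entries of $\mc M_1$ are at most $2V(2L)^N$ in absolute value, and those of $\mc M_2$ are at most $3\omega(2L)^N$.

Put $n=rN$. We expand an $n\times n$ minor of $\mc M$ as a sum of $2^n$ determinants, taking each row from $\mc M_1$ or from $\mc M_2$. Those with more than $11N/10$ rows from $\mc M_1$ vanish. So the absolute value of the minor is at most
\[
\big(6n(2L)^N\big)^n\,V^{11N/10}\,\omega^{(r-11/10)N}.
\]
The product of the last two factors is $Q^{\beta N}$, where
\[
\beta=1.32(r-1)-1.9(r-1.1)=0.19-0.58(r-1)<-\tfrac13.
\]
For the first factor we use $6n\le(12d)^N$ and $24dL\le H^{2\kappa}$. By \eqref{eq:HN} and \eqref{eq:kappa}, it is at most
\[
H^{2\kappa dN^2}\le Q^{2\kappa dc_1N}\le Q^{N/12}.
\]
The proposition follows.
\end{proof}

\subsection{Large solutions}\label{sect:large}
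In this subsection $r=d-1$. Let $\Theta_j(z)$ be the vector \eqref{eq:Theta} attached to the root $\theta_j(z)$ of $f_z$, and let $Y(z)$ be the matrix with columns $\Theta_1,\dots,\Theta_r$. By \eqref{eq:roots}, for $|z|\le Z$ we have
\begin{equation}\label{eq:Y}
H^{1/2}\le|f_z'(\theta_j)|\le H^2,\qquad\|\Theta_j\|\le1,\qquad\|Y^{-1}\|\le H^{O(1)}.
\end{equation}
For the last bound, note that $\det Y$ is the Vandermonde determinant of $\theta_1,\dots,\theta_r$ divided by $\prod_{j\le r}f_z'(\theta_j)$.

By Lemma~\ref{lem:ode} and the chain rule, all the $\Theta_j$ solve a system
\begin{equation}\label{eq:system}
D\psi'=M\psi.
\end{equation}
Here $D(z)=(F_z(1,0)\Disc(F_z))^\nu$, the matrix $M$ has entries in $\Z[z]$, and all degrees are bounded in terms of $d$. On the disc $|z|\le Z$ we have $0<|D(z)|\le H^{O(1)}$, and $Y$ is a fundamental matrix of \eqref{eq:system}.

For a row vector $P\in\Q[z]^r$, define row vectors $P_i$ by
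\[
P_0=P,\qquad P_{i+1}=DP_i'-iD'P_i+P_iM.
\]
By induction, every solution $\psi$ of \eqref{eq:system} satisfies
\begin{equation}\label{eq:Pi}
D^i\,(P\psi)^{(i)}=P_i\psi.
\end{equation}
If $P\in\Z[z]^r$, then all the $P_i$ lie in $\Z[z]^r$.

\begin{lem}\label{lem:zero}
There is a constant $R_0=R_0(d)$ with the following property. Let $\mc H$ be a set of $R\ge R_0$ integers in $[0,L]$, and let $\psi_h$ $(h\in\mc H)$ be non-zero solutions of \eqref{eq:system}. Let $N\ge1$ and $\alpha=\lceil rN/R\rceil+r$. If $P\in\Q[z]^r$ has degree less than $N$, and $P\psi_h$ vanishes to order at least $\alpha$ at $z=h$ for every $h\in\mc H$, then $P=0$.
\end{lem}

\begin{proof}
Suppose $P\ne0$, and put $u_j=P\Theta_j$ for $1\le j\le d$. These functions are non-zero, since $\theta_j$ has degree $d$ over $\CC(z)$, and they are permuted by the Galois group over $\CC(z)$. By Lemma~\ref{lem:galois}, the $\CC$-linear relations among them form a proper $S_d$-stable subspace of $\CC^d$. This subspace contains $(1,\dots,1)$. The quotient of $\CC^d$ by the line through this vector is an irreducible representation of $S_d$, so there are no other relations. Thus $u_1,\dots,u_r$ are linearly independent over $\CC$, and their Wronskian is not identically zero.

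Let $\mc P$ be the square matrix with rows $P_0,\dots,P_{r-1}$, and put $W=\det\mc P\in\Q[z]$. By \eqref{eq:Pi}, $W\det Y$ equals $D^{r(r-1)/2}$ times that Wronskian. Hence $W\ne0$. The recursion for $P_i$ shows that $\deg W<rN+R_0$ for a suitable $R_0=R_0(d)$.

Let $h\in\mc H$. By \eqref{eq:Pi}, the vector $\mc P\psi_h$ vanishes to order at least $\alpha-r+1$ at $h$. Multiplying by the adjugate of $\mc P$, we see that the same holds for $W\psi_h$. Since $\psi_h$ is a non-zero solution and $D(h)\ne0$, we have $\psi_h(h)\ne0$. So $W$ itself vanishes to this order at $h$. It follows that
\[
\deg W\ge R(\alpha-r+1)\ge rN+R,
\]
a contradiction.
\end{proof}

\begin{prp}\label{prp:large}
There are constants $R$ and $c_3$, depending only on $d$ and $\eps$, such that every type $(j,Q)$ with $Q>H^{c_3}$ occurs fewer than $R$ times.
\end{prp}

\begin{proof}
Suppose that $\mc H$ consists of $R\ge R_0$ exceptional integers of type $(j,Q)$, where $Q>H^{c_3}$. For $h\in\mc H$ put
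\[
b_h=(y_h^{d-2},\,x_hy_h^{d-3},\,\dots,\,x_h^{d-2})^{\mathsf T}\in\Z^r,\qquad\psi_h(z)=Y(z)Y(h)^{-1}b_h.
\]
Thus $\psi_h$ is the solution of \eqref{eq:system} with $\psi_h(h)=b_h\ne0$. We take
\[
\Psi=\Theta_j,\qquad\gamma_h=y_h^{d-2}f_h'(\theta_j(h)).
\]
By \eqref{eq:level} and \eqref{eq:Y}, we have $|\gamma_h|\le H^2Q^{11(r-1)/10}$. The entries of $b_h-\gamma_h\Psi(h)$ are
\[
y_h^{d-2}\big((x_h/y_h)^l-\theta_j(h)^l\big)\qquad(0\le l\le d-2),
\]
and by \eqref{eq:roots} and \eqref{eq:approx} these are at most $H^{O(1)}y_h^{-2}$ in absolute value. Since $\psi_h-\gamma_h\Psi$ also solves \eqref{eq:system}, it equals $Y(z)Y(h)^{-1}(b_h-\gamma_h\Psi(h))$. So on the whole disc $|z|\le Z$ we have
\[
\|\psi_h-\gamma_h\Psi\|\le H^{O(1)}y_h^{-2}\le H^{O(1)}Q^{-2}.
\]
Hence \eqref{eq:hyp} holds if $c_3$ is large enough.

Let $N$ be given by \eqref{eq:N}, put $\alpha=\lceil rN/R\rceil+r$, and form the matrix $\mc M$ of Proposition~\ref{prp:det}. By \eqref{eq:Pi} its entries are
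\[
\frac{P_i(h)\,b_h}{i!\,D(h)^i},
\]
with integral numerators. By Lemma~\ref{lem:zero} its columns are linearly independent over $\Q$. So it has a non-zero $rN\times rN$ minor $\Xi$.

By \eqref{eq:baker} and \eqref{eq:HN}, we have $\alpha\le dN+d\le H^{O(1)}$. There is therefore a constant $c_2$, independent of $R$ and $c_3$, such that $i!\,|D(h)|^i\le H^{c_2\alpha}$ for all $i<\alpha$. Clearing denominators row by row and applying Proposition~\ref{prp:det}, we obtain
\[
H^{-c_2\alpha dN}\le|\Xi|\le Q^{-N/4}.
\]
Since $\alpha\le dN/R+d$, this and \eqref{eq:HN} give
\[
\log Q\le4c_2d\,\alpha\log H\le4c_2d^2\Big(\frac{c_1}{R}\log Q+\log H\Big).
\]
Choose $R\ge\max\{R_0,8c_1c_2d^2\}$. Then $\log Q\le8c_2d^2\log H$, which is a contradiction once $c_3\ge8c_2d^2$.
\end{proof}

\subsection{Small solutions}\label{sect:small}
The denominators $D(h)^i$ are too expensive when $Q\le H^{c_3}$. In this range we use Proposition~\ref{prp:det} with $r=2$ and $\alpha=1$.

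\begin{prp}\label{prp:small}
If $\kappa$ is sufficiently small in terms of $d$ and $\eps$, then every type $(j,Q)$ with $Q\le H^{c_3}$ occurs $O(1)$ times.
\end{prp}

\begin{proof}
Let $\mc H$ be the set of all exceptional integers of type $(j,Q)$. By \eqref{eq:HN} we have $N\le c_1c_3$. In this proof, the exponents $O(1)$ do not depend on $\kappa$. Put
\[
\Psi=\frac1Z\begin{pmatrix}\theta_j\\1\end{pmatrix},\qquad\gamma_h=Zy_h,\qquad\psi_h=\gamma_h\Psi+\begin{pmatrix}x_h-\theta_j(h)y_h\\0\end{pmatrix}.
\]
Then \eqref{eq:hyp} holds with $r=2$, by \eqref{eq:roots}, \eqref{eq:approx} and \eqref{eq:level}. We have $\psi_h(h)=(x_h,y_h)^{\mathsf T}$. For $\alpha=1$ the entries of $\mc M$ are therefore the integers $h^lx_h$ and $h^ly_h$, which have size $H^{O(1)}$. By Proposition~\ref{prp:det}, all $2N\times2N$ minors vanish. Cramer's rule now gives polynomials $p_1,p_2\in\Z[z]$, not both zero, of degree less than $N$ and with coefficients of size $H^{O(1)}$, such that
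\[
p_1(h)x_h+p_2(h)y_h=0\qquad(h\in\mc H).
\]

Divide $(-p_2,p_1)$ by its greatest common divisor in $\Z[z]$, and call the result $(u,w)$. The polynomials $u$ and $w$ have no common root, and their coefficients taken together are coprime. These coefficients still have size $H^{O(1)}$, by the multiplicativity of the Mahler measure. The ideal $(u,w)\subseteq\Z[z]$ contains an integer $\rho$ with
\[
1\le\rho\le H^{O(1)}.
\]
Indeed, this is clear if $u$ or $w$ is constant, and otherwise we take the absolute value of the resultant. Discard the fewer than $N$ elements of $\mc H$ which are common roots of $p_1$ and $p_2$. As $x_h$ and $y_h$ are coprime, the remaining elements satisfy
\[
(u(h),w(h))=\lambda_h(x_h,y_h),\qquad\lambda_h\in\Z,\quad\lambda_h\mid\rho.
\]

We first show that most $\lambda_h$ are large. Let $n=\max\{\deg u,\deg w\}$, and let $u_n,w_n$ be the coefficients of $z^n$. The polynomial
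\[
S(z)=F_z(u(z),w(z))=F(u,w)+zq\,G(u,w)
\]
has degree $dn+1\le dN$ and leading coefficient $qG(u_n,w_n)$, which is non-zero because $G$ is irreducible. Discard the at most $2dN$ elements of $\mc H$ at distance less than $1$ from a root of $S$. The remaining elements satisfy
\[
q\le|S(h)|=|\lambda_h|^d\,|F_h(x_h,y_h)|\le|\lambda_h|^dH^{1-\eps},
\]
and hence
\begin{equation}\label{eq:lambda}
|\lambda_h|\ge H^{\eps/(2d)}.
\end{equation}

Suppose that $t\ge N$ elements $h_1,\dots,h_t$ remain, and put $\Pi=\prod_{a<b}|h_a-h_b|\le L^{t^2}$. Let $p$ be a prime. If $p^e$ divides $N$ of the numbers $\lambda_{h_a}$, then $u$ and $w$ vanish modulo $p^e$ at the corresponding $N$ points. Multiplying by the adjugate of the Vandermonde matrix of these points, we find that $p^e$ divides $\Pi$ times each coefficient of $u$ and $w$. So $p^e\mid\Pi$. Thus fewer than $N$ of the $\lambda_{h_a}$ have larger $p$-adic valuation than $\Pi$, and all of them divide $\rho$. We conclude that $\prod_a\lambda_{h_a}$ divides $\rho^N\Pi^t$. With \eqref{eq:lambda} this gives
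\begin{equation}\label{eq:final}
H^{\eps/(2d)}\le\rho^{N/t}L^{t^2}.
\end{equation}

Since $\rho^N\le H^{O(1)}$, we can fix an integer $t=t(d,\eps)\ge c_1c_3$ such that $\rho^{N/t}\le H^{\eps/(8d)}$ in all cases. We then fix $\kappa$ satisfying \eqref{eq:kappa} and $\kappa\le\eps/(8dt^2)$. With these choices \eqref{eq:final} is false. So fewer than $t$ elements remain, and $\#\mc H<t+3dN=O(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mc B$ be the set of generic irreducible forms $F$ of height at most $H$ with $m(F)\le H^{1-\eps}$. For $F\in\mc B$ consider the progression
\[
\mc W(F)=\{F+hqG:h\in\Z,\ 0\le h\le L\}.
\]
If $F+hqG\in\mc B$, then $h$ is exceptional for $F$. There are $O(\log H)$ types, so Propositions~\ref{prp:large} and~\ref{prp:small} give
\[
\#(\mc W(F)\cap\mc B)\ll\log H.
\]

In each coset of $\Z qG$, take the first element $F$ of $\mc B$, then the first element of $\mc B$ beyond $\mc W(F)$, and so on. This covers $\mc B$ by pairwise disjoint progressions $\mc W(F)$. Each has $L+1$ elements, all of height at most $2H$, so there are $O(H^{d+1}/L)$ of them. Therefore
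\[
\#\mc B\ll H^{d+1-\kappa}\log H.
\]
The forms which are not generic are counted by Lemma~\ref{lem:generic}. This proves the theorem for any $\delta<\min\{\kappa,\eta/(2d)\}$.\qed

\begin{rmk}
Baker's theorem enters only through \eqref{eq:baker}, which bounds the number of types and the factorials in Proposition~\ref{prp:large}. The value of $c_0$ affects $\delta$, but not the validity of the argument.
\end{rmk}

\section{Cubic fields and elliptic curves}\label{sect:app}

\subsection{Classes of binary forms}
The quantity $m(F)$ depends only on the class of $F$. We first transfer Theorem~\ref{thm:main} from boxes to classes.

\begin{cor}\label{cor:classes}
Let $d\ge3$ and $0<\eps<1$. There is a $\delta>0$ such that only $O(H^{d+1-\delta})$ classes in $\mc C_d(H)$ satisfy $m(F)\le H^{1-\eps}$.
\end{cor}

\begin{proof}
Let $\delta_0$ be the constant in Theorem~\ref{thm:main}. By that theorem and Lemma~\ref{lem:cusp}, for every $\tau\ge1$ the number of such classes is
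\[
\ll H^{d+1}\tau^{-2}+(\tau^dH)^{d+1-\delta_0}.
\]
We take $\tau=H^{\delta_0/(2d(d+1))}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:mordell} and~\ref{thm:cubic}}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
We may assume $\eps<1/4$. By the Delone--Faddeev correspondence \cite{DF}, the index form $F$ of $\mc O_K$ is an irreducible integral binary cubic form with $\Disc(F)=\Delta_K$ and $m(F)=m(K)$, and it determines $K$ up to isomorphism. If $|\Delta_K|\le X$, then Lemma~\ref{lem:real} shows that the class of $F$ lies in $\mc C_3(H)$, where $H=cX^{1/4}$ and $c\ge1$ is an absolute constant. The inequality $m(K)\le|\Delta_K|^{1/4-\eps}$ implies $m(F)\le H^{1-4\eps}$. The theorem now follows from Corollary~\ref{cor:classes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mordell}]
Suppose that $y_0^2=x_0^3+k$ with $x_0,y_0\in\Z$ and $0<|k|\le X$. The form
\[
F(u,v)=u^3-3x_0uv^2+2y_0v^3
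\]
has discriminant $-108k$ and represents $1$. By Lemma~\ref{lem:real} and Corollary~\ref{cor:classes}, the irreducible forms of this kind lie in $O(X^{1-\delta})$ classes, and each class determines $k$.

If $F$ is reducible, then $F(u,1)$ has an integer root. After a translation it becomes $u(u^2+au+b)$, so that $-108k=b^2(a^2-4b)$. Here $0<|b|\ll X^{1/2}$. For each $b$, the square $a^2$ lies in an interval of length $O(X/b^2)$, which leaves $O(X^{1/2}/|b|)$ values of $a$. This accounts for $O(X^{1/2}\log X)$ values of $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ell}}
By Harron and Snowden \cite{HS}, only $O(X^{1/2})$ curves in $\mc E(X)$ have a non-trivial rational torsion point. By Helfgott and Venkatesh \cite{HV}, an integral Weierstrass equation of discriminant $\Delta\neq0$ has $O(|\Delta|^{0.21})$ integer solutions. So these curves contribute $O(X^{0.71})$ to the sum. From now on we consider only curves $E=E_{A,B}$ for which $E(\Q)$ is torsion-free.

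Call a point of $E(\Z)$ \emph{odd} if it does not lie in $2E(\Q)$. Following Mordell \cite{Mordell}, as in \cite{AH}, we attach to $P=(x_0,y_0)\in E(\Z)$ the quartic form
\[
F_P(u,v)=u^4-6x_0u^2v^2+8y_0uv^3-(4A+3x_0^2)v^4.
\]
It satisfies $F_P(1,0)=1$, and its invariants are $I=-48A$ and $J=-1728B$.

We claim that $F_P$ is irreducible if $P$ is odd. The line of slope $u$ through $P$ meets $E$ in two further points. Their $x$-coordinates are the roots of
\[
x^2+(x_0-u^2)x+(x_0^2+A-2y_0u+x_0u^2),
\]
whose discriminant is $F_P(u,1)$. A rational root of $F_P(u,1)$ would thus give $P'\in E(\Q)$ with $2P'=-P$. If $F_P$ were a product of two rational quadratic forms, then its cubic resolvent $T^3-3IT+J$ would have a rational root. The substitution $T=-12x$ turns the resolvent into $-1728(x^3+Ax+B)$, so $E$ would have a rational point of order two. This proves the claim.

By Lemma~\ref{lem:real}, the forms attached to odd points on curves in $\mc E(X)$ have their classes in $\mc C_4(cX^{1/6})$, for an absolute constant $c$. They satisfy $m(F_P)=1$. By Corollary~\ref{cor:classes} they lie in $O(X^{5/6-\delta_1})$ classes, for some $\delta_1>0$.

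Each class determines $A$ and $B$, and it comes from $O(1)$ odd points. To see this, fix a form $F$ in the class and write $F_P=F\circ\gamma_P$ with $\gamma_P\in\SL_2(\Z)$. The first column of $\gamma_P$ solves $F(u,v)=1$, so by Theorem~\ref{thm:bs} it takes $O(1)$ values. If $\gamma_P$ and $\gamma_{P'}$ have the same first column, then $F_{P'}(u,v)=F_P(u+bv,v)$ for some $b\in\Z$. Comparing the coefficients of $u^3v$ gives $b=0$, and so $P=P'$. Hence the total number of odd points is $O(X^{5/6-\delta_1})$.

It remains to count the integral points in $2E(\Q)$. For each prime $p$, the rational points which are not $p$-integral, together with the point at infinity, form a subgroup. So if $P'\in E(\Q)$ and $2P'$ is integral, then $P'$ is integral. As $E(\Q)$ is finitely generated and torsion-free, repeated halving shows that a curve with an integral point has an odd point. There are thus $O(X^{5/6-\delta_1})$ such curves.

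Finally, if $P'$ and $2P'$ are both integral, then $y(P')^2$ divides $4A^3+27B^2$, as in the proof of the Nagell--Lutz theorem \cite[Section VIII.7]{Silverman}. By the divisor bound, each of our curves has $O(X^{\delta_1/2})$ integral points in $2E(\Q)$. Altogether
\[
\sum_{E\in\mc E(X)}\#E(\Z)\ll X^{0.71}+X^{5/6-\delta_1/2},
\]
which proves the theorem.\qed

\end{document}
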